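\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{main:torelli}{Theorem~\ref{thrm:main}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\defeq}{:=}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\F}{F}

\numberwithin{equation}{section}

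\begin{document}

\title{The Torelli group in genus three is finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Torelli group $\I_3$ of a closed surface of genus three is finitely presented. We first use Morse theory to show that a whole sphere of characters lies in the BNSR-invariant $\Sigma^2$ of certain extensions of a surface braid group. This lets us control the orbit of a relation of $\I_3$ under one Dehn twist. Bounded generation of $\Sp_6(\Z)$ and centrality of $K_2$ then give control under the full mapping class group. It follows that $\I_3$ is of type $\F_2$ but not $\F_3$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

The Bieri--Neumann--Strebel--Renz (BNSR) invariants \cite{bieri87,bieri88} decide the finiteness properties of kernels of maps to abelian groups. Given an action on a suitable complex they can be computed by Morse theory and covering arguments, as Zaremsky did for the Houghton groups \cite{zaremsky20}. Kernels of maps onto non-abelian groups are much less understood. The best known example is the \emph{Torelli group} $\I_g$, the kernel of the map from the mapping class group $\Mod_g$ onto $\Sp_{2g}(\Z)$. The group $\I_2$ is free of infinite rank \cite{mccullough86,mess92}, and Johnson proved that $\I_g$ is finitely generated for $g\ge3$ \cite{johnson83}. Whether these groups are finitely presented is an old problem; see \cite[Problem~29]{birman74} and \cite[Problem~2.9]{kirby97}.

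There has been much recent progress on homology. Minahan and Putman showed that $H_2(\I_g;\mathbb{Q})$ is finite dimensional for $g\ge5$ \cite{minahan25}, and Gaifullin that $H_k(\I_g;\Z)$ is finitely generated for $k\le g-2$ \cite{gaifullin26a}. The case $k=2$, $g=3$ lies outside this range, and only one degree below $H_3(\I_3;\Z)$, which Johnson and Millson showed is not finitely generated (see \cite{mess92}). Very recently Gaifullin proved that $H_2(\I_3;\Z)$ is nonetheless finitely generated \cite{gaifullin26b}. We settle the finite presentation problem in this genus.

\begin{main:torelli}
The Torelli group $\I_3$ is finitely presented.
\end{main:torelli}

From \cite{gaifullin26a} we take the plan of treating one transvection first and then using bounded generation of the symplectic group. Two things stand in the way. First, the complex of homologous curves, whose connectivity \cite{minahan23} is what controls a transvection, is only a graph in genus three, and its loops produce relations. Using the weight function of Hatcher and Margalit \cite{hatcher12} on the complex of cycles, we show that these relations all come from stabilizers of curves. The stabilizers are not even finitely generated, but we can control them by a computation of $\Sigma^2$. This is the heart of the paper. Second, $\Sp_6(\Z)$ does not act on the set of relations, so bounded generation cannot be applied directly. We deal with this using the Steinberg group over a ring of integer valued functions. BNSR-invariants were brought into the study of Torelli groups by Ershov and He \cite{ershov18}; see also \cite{church22}, and see \cite{ershov26} for finite presentability of some partial Torelli subgroups of $\operatorname{Aut}(F_n)$.

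Section~\ref{sec:background} lists the results we cite. Section~\ref{sec:results} states the theorem, the two propositions behind it, and some consequences. The complexes are introduced in Section~\ref{sec:cpx}. We prove the two propositions in Sections~\ref{sec:stab} and~\ref{sec:transv}, and the theorem in Section~\ref{sec:proof}.

\section{Background}\label{sec:background}

\subsection{Torelli groups}

Let $S_g$ be a closed oriented surface of genus $g$. We refer to \cite{farb12} for standard facts, such as the Birman exact sequence and the finite presentability of $\Mod_g$. Curves and arcs are simple and taken up to isotopy. The Dehn twist $T_c$ acts on $H_1(S_g)$ by the transvection $t_{[c]}$, where $t_y(z)\defeq z+\langle y,z\rangle y$. If $y_1,\dots,y_r$ are pairwise orthogonal then the $t_{y_i}$ commute, and $\prod t_{y_i}^{n_i}$ determines and is determined by $\sum n_i\,y_i\otimes y_i$. Two oriented non-separating multicurves whose components have the same homology classes lie in the same $\I_g$-orbit.

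\begin{cit}\cite{johnson83,mess92}\label{cit:torelli}
The group $\I_3$ is finitely generated, and $\I_2$ is free.
\end{cit}

For a commutative ring $R$, let $\St(R)$ be the Steinberg group of type $C_3$. It has generators $x_\alpha(a)$, for $\alpha$ a root and $a\in R$. The relations are additivity in $a$ and the Chevalley commutator formulas for pairs of non-opposite roots. We also write $x_\alpha(a)$ for the image in $\Sp_6(R)$.

\begin{cit}\label{cit:sp}
\leavevmode
\begin{enumerate}
\item \cite{borel73} The group $\Sp_6(\Z)$ is of type $\F_\infty$.
\item \cite{tavgen91} There are roots $\alpha_1,\dots,\alpha_\ell$ such that every element of $\Sp_6(\Z)$ has the form $x_{\alpha_1}(a_1)\cdots x_{\alpha_\ell}(a_\ell)$ with $a_i\in\Z$.
\item \cite{lavrenov15,lavrenov24} For every commutative ring $R$, the kernel of $\St(R)\to\Sp_6(R)$ is central.
\end{enumerate}
\end{cit}

\begin{cit}[Asymmetric 1-2-3 Theorem \cite{bridson13}]\label{cit:123}
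Let $G_1\to Q$ and $G_2\to Q$ be epimorphisms, with $G_1$ and $G_2$ finitely presented and $Q$ of type $\F_3$. If one of the two kernels is finitely generated then $G_1\times_Q G_2$ is finitely presented.
\end{cit}

\subsection{BNSR-invariants}

For $G$ of type $\F_m$, the invariant $\Sigma^m(G)$ is a subset of the sphere of positive rays $[\chi]$ in $\Hom(G,\R)$. We need three facts. For the first, see \cite{meinert97}, \cite{bux04} and \cite[Remark~1.2]{zaremsky20}. Here $Y^{h\le t}$ denotes the union of the closed cells on which $h\le t$.

\begin{cit}\label{cit:sigma}
Let $G$ act cocompactly on a contractible complex $Y$ with cell stabilizers of type $\F_\infty$. Let $0\ne\chi\in\Hom(G,\R)$, and let $h\colon Y\to\R$ be continuous with $h(gy)=h(y)-\chi(g)$. If every $Y^{h\le t}$ is $(m-1)$-connected then $[\chi]\in\Sigma^m(G)$.
\end{cit}

\begin{cit}\cite{bieri87,bieri88,renz88}\label{cit:renz}
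Let $G$ be of type $\F_m$. Then $\Sigma^m(G)$ is open. A subgroup $N\ge[G,G]$ is of type $\F_m$ if and only if $\Sigma^m(G)$ contains $[\chi]$ for all non-zero $\chi$ vanishing on $N$.
\end{cit}

\begin{cit}\cite{meinert97}\label{cit:meinert}
Let $G$ be the fundamental group of a finite graph of finitely presented groups. Suppose $\chi\in\Hom(G,\R)$ is non-zero on all vertex and edge groups, and that its restrictions lie in $\Sigma^2$ of each vertex group and in $\Sigma^1$ of each edge group. Then $[\chi]\in\Sigma^2(G)$.
\end{cit}

\subsection{Morse theory}

Our complexes have convex polytopes as cells. We use the following form of the Morse Lemma of \cite{bestvina97}. It is proved by projecting radially away from an interior point of each cell $\sigma$.

\begin{lemma}[Morse Lemma]\label{lem:morse}
Let $\mathcal{S}$ be a set of cells of a complex $Z$, no two of which lie in a common cell. Let $Z'$ be obtained by deleting all cells that contain a member of $\mathcal{S}$. Up to homotopy, $Z$ is obtained from $Z'$ by attaching a cone along $\partial\sigma*\lk_Z\sigma$ for each $\sigma\in\mathcal{S}$. If these joins are $(m-1)$-connected, then $Z'\to Z$ is bijective on $\pi_k$ for $k<m$ and surjective on $\pi_m$.
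\end{lemma}

Suppose $h\colon Y\to\R$ is affine on cells and integer valued on vertices. A cell is \emph{level} if $h$ is constant on it. The \emph{top face} of a cell is the face on which $h$ is largest. The \emph{descending link} of a level cell $\sigma$ is the part of $\lk\sigma$ formed by the cells with top face $\sigma$. We can pass from $Y^{h\le n-1}$ to $Y^{h\le n}$ by adding the level cells of height $n$ in order of dimension, each with all the cells of which it is the top face. The links in Lemma~\ref{lem:morse} are then the descending links.

If $G$ acts on a connected complex $Y$, put $G(Y)\defeq\pi_1(EG\times_GY)$. This group fits into an exact sequence $1\to\pi_1(Y)\to G(Y)\to G\to1$, and it acts on the universal cover of $Y$ with the same stabilizers that $G$ has on $Y$.

\section{Compact homomorphisms and statement of results}\label{sec:results}

Most groups in the proof are not finitely presented, so we work with a relative notion.

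\begin{definition}[Compact]
A homomorphism is \emph{compact} if it factors through a finitely presented group.
\end{definition}

From now on $\I\defeq\I_3$. For a non-separating curve $c$ in $S_3$, let $\I_c$ be its stabilizer in $\I$. Cutting along $c$ and capping with two disks gives a homomorphism $\kappa$ from the stabilizer of the oriented curve $c$ in $\Mod_3$ to $\Mod_2$, which takes $\I_c$ to $\I_2$. Fix a primitive class $x\in H_1(S_3)$, and let $\Gamma\le\Mod_3$ be the preimage of $\langle t_x\rangle$.

\subsection{Statement of results}

\begin{theorem}\label{thrm:main}
The Torelli group $\I_3$ is finitely presented.
\end{theorem}

The theorem will follow from the second of the next two propositions, which in turn relies on the first.

\begin{proposition}\label{prop:stab}
For every finitely generated $F'\le\I_2$, the inclusion $\I_c\cap\kappa^{-1}(F')\to\I_c$ is compact.
\end{proposition}

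\begin{proposition}\label{prop:transv}
For every homomorphism $\rho$ from a finitely presented group to $\Gamma$, the restriction $\rho^{-1}(\I)\to\I$ is compact.
\end{proposition}

\subsection{Consequences}

\begin{corollary}
The group $\I_3$ is of type $\F_2$ but not $\F_3$. If $N\le\I_3$ has finite index and $M$ is an $N$-module that is finitely generated over $\Z$, then $H_2(N;M)$ is finitely generated.
\end{corollary}

\begin{proof}
Type $\F_3$ fails because $H_3(\I_3;\Z)$ is not finitely generated \cite{mess92}. The last claim holds for every finitely presented group.
\end{proof}

The case $N=\I_3$, $M=\Z$ is Theorem~A of \cite{gaifullin26b}.

\begin{corollary}
The Torelli group of a genus three surface with one puncture, or with one boundary component, is finitely presented. So is the preimage in $\Mod_3$ of any finitely presented subgroup of $\Sp_6(\Z)$.
\end{corollary}

\begin{proof}
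The first two groups map onto $\I_3$ with kernel the fundamental group of $S_3$ or of its unit tangent bundle. Finite presentability passes to extensions.
\end{proof}

\section{Complexes}\label{sec:cpx}

\subsection{The complex of cycles}\label{sec:cycles}

Let $S$ be a closed oriented surface, possibly with marked points, and let $a\in H_1(S)$ be primitive. Multicurves will be oriented, and will lie in the complement of the marked points, but their homology classes are always taken in $S$. A multicurve is \emph{reduced} if no non-trivial non-negative combination of its curves is null-homologous. The \emph{complex of cycles} $\B(S,a)$ consists of the formal sums $\sum k_cc$ that represent $a$, where the $k_c$ are positive reals and $c$ ranges over a reduced multicurve. The sums with a given multicurve form an open cell, whose closure is a convex polytope. The \emph{weight} $W\defeq\sum k_c$ is affine on cells.

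\begin{cit}\cite{bestvina10,hatcher12}\label{cit:cycles}
If $S$ has no marked points then $\B(S,a)$ is contractible.
\end{cit}

The \emph{pieces} of a cell are the components of $S$ cut along its multicurve. A boundary circle of a piece $R$ is an \emph{output} if its orientation agrees with the boundary orientation, and an \emph{input} otherwise. Thus $\partial R$ is the sum of the outputs minus the sum of the inputs. One moves within a cell by adding multiples of the $\partial R$, so a cell with $k$ pieces has dimension $k-1$. In particular the multicurve of a vertex is non-separating, and its coefficients are integers.

A cell having $\sigma$ as a facet is obtained by dividing one piece of $\sigma$ into a \emph{lower} piece $R^-$ and an \emph{upper} piece $R^+$, along new curves that are all outputs of $R^-$. One enters this cell from $\sigma$ by adding a positive multiple of $\partial R^-$. These cells are the vertices of $\lk\sigma$. The multicurve of any cell properly containing $\sigma$ is the union of the multicurves of its faces of this kind.

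\subsection{Three links}\label{sec:links}

In this subsection $R$ is a punctured surface whose punctures are divided into inputs and outputs; boundary circles are treated as punctures. An \emph{in-arc} is an arc joining two distinct inputs, and an \emph{out-arc} is an arc joining two distinct outputs. As a vertex of the complexes in the next definition, such an arc stands for the curve bounding its regular neighborhood.

\begin{definition}[The complexes $\A$ and $\LL_w$]\label{def:links}
First let $R$ be a torus with two inputs and two outputs. A \emph{middle pair} is a pair of curves dividing $R$ into two planar pieces, one containing the inputs and the other the outputs. Let $\LL_1$ be the complex whose simplices are the disjoint families of in-arcs, out-arcs and middle pairs. Let $\A\subseteq\LL_1$ be the bipartite graph spanned by the arcs.

Now let $R$ be a sphere with inputs $u_1,u_2,u_3$ and outputs $v_1,v_2,v_3$. A \emph{middle curve} is a curve separating the inputs from the outputs. Let $\LL_3$ be the full subcomplex of the curve complex spanned by the in-arcs, out-arcs and middle curves. A \emph{skew curve} is a curve enclosing exactly $u_1,u_3,v_2$ or exactly $u_2,u_3,v_1$. To get $\LL_2$, take the full subcomplex spanned by $\LL_3$ and the skew curves, and delete each simplex that contains both a $u_1u_2$-arc and a $v_1v_2$-arc.
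\end{definition}

In each of these complexes, distinct vertices of the same kind intersect. The link of a middle pair, a middle curve or a skew curve is the join of a non-empty set of in-arcs with a non-empty set of out-arcs, so it is connected.

\begin{lemma}\label{lem:torus}
The complex $\LL_1$ is simply connected, and $\A$ is connected.
\end{lemma}

\begin{proof}
Replace the punctures by boundary circles and mark a point on each input. Let $X$ be the complex of systems of arcs joining these two points and having connected complement. By Harer's theorem (\cite[Theorem~1.4]{harer85}, see also \cite{wahl13}), on a surface of genus $g$ with any number of further boundary circles this complex is $(2g-1)$-connected. So $X$ is simply connected.

Map $X$ to $\LL_1$ as follows. A vertex goes to the corresponding in-arc. For an edge $\{\delta,\delta'\}$, the loop $\delta\cup\delta'$ is non-separating, so the boundary of its neighborhood is a middle pair $m$. Send the edge to the path $\delta,m,\delta'$. The complement of a $2$-simplex of $X$ is connected, so it contains an out-arc. The image of the boundary of the simplex lies in the link of this out-arc, and hence the map extends.

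Every vertex of $\LL_1$ is equal or adjacent to an in-arc, so $\LL_1$ is connected. Paths can be pushed off the middle pairs. Hence $\A$ is connected, and every loop in $\LL_1$ is homotopic to a loop $\delta_0,\epsilon_1,\delta_1,\epsilon_2,\dots$ alternating between in-arcs and out-arcs. Lift each $\delta_i$ to $X$, and join the lifts of $\delta_{i-1}$ and $\delta_i$ by a path in Harer's complex for $R\setminus\epsilon_i$. The image of this path lies in the star of $\epsilon_i$. Thus our loop is homotopic to the image of a loop in $X$, and so is null-homotopic.
\end{proof}

For the other two complexes we use a covering argument. For a sphere with three inputs and $k\ge1$ further punctures, let $X_k$ be the following complex. Its vertices are the in-arcs, which come in three \emph{types} according to their endpoints. Its simplices are the sets of in-arcs of distinct types having disjoint interiors.

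\begin{lemma}\label{lem:triangles}
The complex $X_k$ is simply connected, and the vertices of any two types span a connected subgraph.
\end{lemma}

\begin{proof}
Fix a triangle in $S^2$ with vertices $u_1,u_2,u_3$ and sides $e_1,e_2,e_3$. Let $C$ be the universal cover of the space of ordered configurations of $k$ points in $S^2\setminus\{u_1,u_2,u_3\}$. By the Birman exact sequence, a point of $C$ is a configuration together with an isotopy class of markings $f$ of the resulting punctured sphere by $R$.

For an in-arc $\delta$ with the same endpoints as $e_i$, let $U_\delta\subseteq C$ be the open set where the configuration misses $e_i$ and $f(\delta)$ is isotopic to $e_i$. This set is connected, because an orientation preserving homeomorphism of $S^2$ that fixes the $u_j$ and preserves $e_i$ is isotopic to the identity through such homeomorphisms. Every simplex of $X_k$ can be carried to sides of the triangle by a homeomorphism, so $X_k$ is the nerve of the $U_\delta$.

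A configuration outside $\bigcup U_\delta$ has a point on each of the three sides. This condition has codimension three, so $\bigcup U_\delta$ is simply connected. The nerve of a cover of a simply connected manifold by connected open sets is simply connected. With only two types, the uncovered set has codimension two, so the union and the nerve are connected.
\end{proof}

\begin{lemma}\label{lem:sphere}
The complexes $\LL_2$ and $\LL_3$ are simply connected. The links in $\LL_2$ of $u_1u_2$-arcs and of $v_1v_2$-arcs are connected.
\end{lemma}

\begin{proof}
Let $\LL$ be either complex. Map the $1$-skeleton of $X_3$ to $\LL$ by sending an edge $\{\delta,\delta'\}$ to the path $\delta,m,\delta'$, where $m$ is the middle curve bounding a neighborhood of $\delta\cup\delta'$.

We first extend this map over the $2$-simplices. Such a simplex is a triangle $\delta_{12}\cup\delta_{23}\cup\delta_{13}$ in $R$, where $\delta_{ij}$ joins $u_i$ to $u_j$. Two of the outputs lie on the same side of it, so some out-arc misses the triangle. The image of the boundary of the simplex lies in the link of this out-arc in $\LL_3$. The same works in $\LL_2$ if the out-arc can be chosen to end at $v_3$.

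So suppose that $\LL=\LL_2$ and that $v_3$ is alone on its side. On the other side draw an arc $\delta'_{13}$ that forms with $\delta_{13}$ a bigon containing only $v_2$. The triangle $\delta_{12}\cup\delta_{23}\cup\delta'_{13}$ has $v_2$ and $v_3$ on the same side, so it has already been dealt with. It remains to contract the image of the square $\delta_{13},\delta_{12},\delta'_{13},\delta_{23}$. Join $v_1$ to $v_3$ by an arc $\epsilon$ that meets only $\delta_{23}$ among these four arcs, and by an arc $\epsilon'$ that meets only $\delta_{12}$. One half of the square maps into the star of $\epsilon$, and the other half into the star of $\epsilon'$. So its image is homotopic to the loop $\delta_{13},\epsilon,\delta'_{13},\epsilon'$. This loop lies in the link of the skew curve that bounds a neighborhood of the bigon.

We now have a map $X_3\to\LL$. Every vertex of $\LL$ is equal or adjacent to an in-arc, so $\LL$ is connected. Given a loop in $\LL$, push it off the skew curves. Then replace each edge from an out-arc to a middle curve $m$ by a path through a $u_1u_3$-arc inside $m$. The loop now consists of segments $\delta,z,\delta'$, where $\delta,\delta'$ are in-arcs and $z$ is a middle curve or an out-arc. Join $\delta$ to $\delta'$ in the complex $X_1$ or $X_2$ of the component of $R\setminus z$ containing the inputs. If $\LL=\LL_2$ and $z$ is a $v_1v_2$-arc, use only arcs ending at $u_3$, as Lemma~\ref{lem:triangles} allows. The image of this path lies in the star of $z$. Thus the loop is homotopic to the image of a loop in $X_3$, and so is null-homotopic.

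The paths just constructed also show that the link in $\LL_2$ of a $v_1v_2$-arc is connected. The case of a $u_1u_2$-arc is symmetric.
\end{proof}

\section{Curve stabilizers}\label{sec:stab}

In this section we prove Proposition~\ref{prop:stab}. Mark two points $p,q$ on $S_2$, and let $\Mod_{2,2}$ be the mapping class group fixing each of them. The kernel $P$ of $\Mod_{2,2}\to\Mod_2$ is the pure braid group of $S_2$ on two strands. Let $G\le\Mod_{2,2}$ be the preimage of $\I_2$. Fix an arc $\gamma$ from $q$ to $p$, and define
\[
\nu\colon G\to H_1(S_2)\text{,}\qquad \nu(g)\defeq[g\gamma-\gamma]\text{.}
\]
This is a $\Mod_{2,2}$-equivariant homomorphism, and it is surjective on $P$.

The stabilizer of the oriented curve $c$ in $\Mod_3$ is an extension of $\Mod_{2,2}$ with kernel $\langle T_c\rangle$. An element maps into $\ker\nu$ exactly when it acts trivially on $H_1(S_2,\{p,q\})=H_1(S_3)/\langle[c]\rangle$, that is, when it acts on $H_1(S_3)$ by a power of $t_{[c]}$. Hence
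\begin{equation}\label{eq:stab}
\I_c\cong\ker\nu\text{,}
\end{equation}
and $\kappa$ corresponds to forgetting $p$ and $q$.

Given a finitely generated free group $F$ and a homomorphism $F\to\I_2$, not necessarily injective, put $G_F\defeq G\times_{\I_2}F$. This is a semidirect product $P\rtimes F$, so it is finitely presented. We also write $\nu$ for the induced map on $G_F$. The main work is to prove the following.

\begin{lemma}[One character]\label{lem:one}
There is a primitive $\beta\in H^1(S_2;\Z)$ such that $[\beta\nu]\in\Sigma^1(P)$, and such that $[\beta\nu]\in\Sigma^2(G_F)$ for some $F$.
\end{lemma}

\subsection{The complex and its height function}

Fix a primitive $a\in H_1(S_2)$. Let $B$ be the complex $\B(S_2,a)$ without marked points, and $Y$ the one with marked points $p,q$. Forgetting the points gives a map $Y\to B$.

\begin{lemma}\label{lem:fibers}
The fibers of $Y\to B$ are contractible. Over each cell of $B$ there are finitely many $P$-orbits of cells, and their stabilizers in $P$ are of type $\F_\infty$.
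\end{lemma}

\begin{proof}
Forget first $q$ and then $p$. As in \cite{kent09}, the fiber of either map over a cycle is the Bass--Serre tree dual to its multicurve, with the action of the point pushing group $\pi_1(S_2\setminus p)$ or $\pi_1(S_2)$. These actions are cocompact, with finitely generated free stabilizers. The group $P$ is an extension of the second group by the first, and the claims follow.
\end{proof}

The complex $B$ is a tree, and each of its edges has two pairs of pants as pieces. We only use vertices of weight at most $3$ and the edges between them. A vertex of weight $1$ is a single curve, and all edges at it lead to weight $2$. A vertex of weight $2$ or $3$ has the form $d_1+d_2$ or $2d_1+d_2$. Its piece is a sphere with inputs $u_1,u_2$ and outputs $v_1,v_2$, where $u_i$ and $v_i$ are the two sides of $d_i$. An edge at such a vertex is \emph{light} if its lower piece contains $u_1,u_2$, and \emph{heavy} if its lower piece contains $u_i,v_j$ with $i\ne j$. No other division is reduced. Light edges lead from weight $3$ to $2$ and from $2$ to $1$. Heavy edges lead from weight $2$ to $3$.

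Let $h\colon Y\to\R$ be algebraic intersection number with $\gamma$. Choose its sign so that adding $\partial R$ lowers $h$ by $1$ when $R$ contains $p$ but not $q$. Then $h$ is affine on cells, is integer valued on vertices, and satisfies
\[
h(gy)=h(y)-\beta\nu(g)\qquad(g\in G)\text{,}
\]
where $\beta=\pm\langle a,\cdot\rangle$. A cell is level exactly when $p$ and $q$ lie in the same piece. Apart from vertices, there are thus three kinds of level cell.
\begin{itemize}
\item A \emph{pants edge} lies over an edge of $B$, with $p,q$ in the same pair of pants.
\item An \emph{annular edge} lies over a vertex of $B$. One curve is doubled, and $p,q$ lie in the annulus between the two copies.
\item An \emph{annular $2$-cell} lies over an edge $e$ of $B$, again with $p,q$ between the copies of a doubled curve. Its sides are two pants edges, together with one annular edge over each endpoint of $e$ in which that curve occurs.
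\end{itemize}

Let $y$ be a vertex of $Y$ over a vertex $b$ of weight $w\le3$. An edge at $y$ descends exactly when $p$ is in its lower piece and $q$ in its upper piece. In the piece of $y$, regard $p$ as one more input and $q$ as one more output, writing $u_3=p$ and $v_3=q$ if $w>1$. Then we have the following dictionary.
\begin{itemize}
\item The descending edges over $b$ are the in-arcs ending at $p$ and the out-arcs ending at $q$. They span a graph $A$, which equals $\A$ if $w=1$.
\item If $w=1$, the other descending edges are the middle pairs.
\item Over light edges, the descending edges are the middle curves, and the pants edges are the $u_1u_2$-arcs and $v_1v_2$-arcs. A disjoint pair of such pants edges spans an annular $2$-cell whose doubled curve does not occur in $b$.
\item Over heavy edges, the descending edges are the skew curves.
\end{itemize}
Disjoint families of these span simplices of $\lk y$. So we can view $\LL_w$ as a subcomplex of $\lk y$. For an edge $e$ at $b$, let $\LL^e$ be the part of $\LL_w$ lying over the closed edge $e$. The $\LL^e$ cover $\LL_w$, and any two meet in $A$. For a family $E$ of edges at $b$, with repetitions allowed, let $\LL(E)$ be the result of gluing the corresponding $\LL^e$ along $A$.

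\begin{lemma}[Finitely many edges suffice]\label{lem:finite}
There is a non-empty finite set $E_b$ of edges at $b$, containing a light edge if $w>1$, such that $\LL(E)$ is simply connected for every $y$ over $b$ and every family $E$ containing $E_b$.
\end{lemma}

\begin{proof}
Build $\LL^e$ from $A$ as follows. First add the middle pairs, middle curves or skew curves, whose links in $A$ are joins of non-empty sets. Next add any $u_1u_2$-arcs and $v_1v_2$-arcs, with their links in $\LL_2$, which are connected by Lemma~\ref{lem:sphere}. If $w=3$, finally add the edges between these arcs, whose links are non-empty. By the Morse Lemma, $A\to\LL^e$ is bijective on $\pi_0$ and surjective on $\pi_1$.

By Lemmas~\ref{lem:torus} and~\ref{lem:sphere}, $\LL_w$ is simply connected. So $A$ is connected, and $\pi_1(A)$ is generated by the kernels $K_e$ of the maps $\pi_1(A)\to\pi_1(\LL^e)$. Also $\pi_1(\LL(E))$ is the quotient of $\pi_1(A)$ by the $K_e$ with $e\in E$.

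By Lemma~\ref{lem:fibers}, the stabilizer $P_y$ is finitely presented and acts cocompactly on $A$ with finitely generated stabilizers. Hence $P_y(A)$ is finitely generated, and $\pi_1(A)$ is the normal closure in $P_y(A)$ of a finite set. Each $K_e$ is normal in $P_y(A)$, because $P$ acts trivially on $B$. Thus finitely many $K_e$ generate $\pi_1(A)$. There are finitely many $P$-orbits of vertices $y$ over $b$, so one finite set works for all of them.
\end{proof}

\subsection{The computation}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Let $b_0\in B$ have weight $1$. In the fiber of $Y$ over $b_0$, vertices have the connected descending link $\A$. Annular edges have non-empty descending links, since the annulus can be divided with $p$ below $q$. So the sublevel complexes of this contractible fiber are connected. Citation~\ref{cit:sigma} and Lemma~\ref{lem:fibers} give $[\beta\nu]\in\Sigma^1(P)$.

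Next we construct $F$. The $\I_2$-orbit of a vertex of $B$ is determined by the homology classes of its curves. So the vertices of weight $1$ form one orbit. The heavy edges at a vertex of weight $2$ lead to at most two orbits, and the light edges at those vertices lead back to the original orbit. Hence there is a finite set $V\ni b_0$ of orbit representatives such that, for each $b\in V$ and $e\in E_b$, the other endpoint of $e$ is $f_eb'$ for some $b'\in V$ and $f_e\in\I_2$. Form a finite graph on $V$ with an edge from $b$ to $b'$ for each such $e$. Let $F$ be the fundamental group of one of its components, and let the tree $\T$ be the universal cover of that component. The $f_e$ define a homomorphism $F\to\I_2$ and an equivariant map $\T\to B$. The images of the edges at any vertex of $\T$ include an $\I_2$-translate of the corresponding set $E_b$.

Put $Z\defeq Y\times_B\T$. By Lemma~\ref{lem:fibers}, $Z$ is contractible and $G_F$ acts on it cocompactly with stabilizers of type $\F_\infty$. By Citation~\ref{cit:sigma}, it suffices to show that each inclusion $Z^{h\le n-1}\to Z^{h\le n}$ is bijective on $\pi_0$ and $\pi_1$. We add the level cells of height $n$ in five stages, each level cell coming with all the cells of which it is the top face. Weights refer to the underlying vertices of $B$.
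\begin{enumerate}
\item Add the vertices of weight $1$.
\item Add the vertices of weight $2$, with the pants edges joining them to vertices of weight $1$.
\item Add the annular edges of weights $1$ and $2$, with the annular $2$-cells lying between weights $1$ and $2$.
\item Add the vertices of weight $3$, with the remaining pants edges. Also add those annular $2$-cells between weights $2$ and $3$ whose doubled curve does not occur at weight $3$.
\item Add the annular edges of weight $3$, with the remaining annular $2$-cells.
\end{enumerate}
Each stage produces a subcomplex. Every cell added in a stage contains exactly one of the vertices or annular edges named at the start of that stage, so the Morse Lemma applies with these as $\mathcal{S}$.

In stages (1), (2) and (4), the dictionary shows that the link of a new vertex is $\LL(E)$, where $E$ is the family of edges at the vertex of $\T$ below it. This is simply connected by Lemma~\ref{lem:finite}.

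In stages (3) and (5), the link of a new annular edge $\sigma$ is a join of two discrete sets. The first consists of the divisions of the annulus with $p$ below $q$. The second consists of the divisions of the other piece that give the annular $2$-cells added with $\sigma$. It is non-empty, since every vertex of $\T$ lies on an edge, and on a light edge if its weight exceeds $1$. So $\lk\sigma$ is connected and $\partial\sigma*\lk\sigma$ is simply connected.
\end{proof}

We now use symmetry to pass from one character to all of them, as in \cite{ershov18,church22}.

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Consider the sphere of rays in $H^1(S_2;\R)$. Let $\Omega_1$ be the set of $[\beta]$ with $[\beta\nu]\in\Sigma^1(P)$. Let $\Omega_2$ be the set of $[\beta]$ with $[\beta\nu]\in\Sigma^2(G_F)$ for some $F$. Both sets are open by Citation~\ref{cit:renz}. Conjugating by $\Mod_{2,2}$ shows that both are $\Sp_4(\Z)$-invariant, so by Lemma~\ref{lem:one} they contain all rational rays. For any $\beta\ne0$, choose a primitive $z\in H_1(S_2)$ with $\beta(z)\ne0$. The rays $[\beta\circ t_z^n]$ converge to a rational ray, so they eventually lie in $\Omega_1\cap\Omega_2$. Thus both sets are the whole sphere.

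By compactness, finitely many groups $F_1,\dots,F_k$ account for all of $\Omega_2$. The given subgroup $F'\le\I_2$ is free by Citation~\ref{cit:torelli}. Put $F\defeq F_1*\cdots*F_k*F'$. For each $i$, the group $G_F$ is a multiple HNN extension of $G_{F_i}$ with edge groups $P$. By Citation~\ref{cit:meinert} we get $[\beta\nu]\in\Sigma^2(G_F)$ for all $\beta\ne0$. So the kernel of $\nu$ on $G_F$ is finitely presented, by Citation~\ref{cit:renz}. In view of \eqref{eq:stab} and the maps $G_{F'}\to G_F\to G$, the inclusion $\I_c\cap\kappa^{-1}(F')\to\I_c$ factors through this kernel.
\end{proof}

\section{Transvections}\label{sec:transv}

In this section we prove Proposition~\ref{prop:transv}. Let $\chi\colon\Gamma\to\Z$ be the map with kernel $\I$ that sends lifts of $t_x$ to $1$.

\subsection{Good groups}

Each group $\Delta$ in this subsection comes with a homomorphism to $\Gamma$. We write $\chi$ also for the composite $\Delta\to\Z$, and $\Delta^0$ for its kernel.

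\begin{definition}[Good, fibered]
The group $\Delta$ is \emph{good} if $\Delta_1^0\to\I$ is compact for every finitely presented group $\Delta_1$ mapping to $\Delta$. It is \emph{fibered} if $\chi$ is onto and $\Delta^0$ is finitely generated. It is \emph{locally fibered} if every finite subset lies in a fibered subgroup.
\end{definition}

Our goal is to show that $\Gamma$ is good. Directed colimits of good groups are good. So is any group whose map to $\Gamma$ factors through a good group.

\begin{lemma}\label{lem:fibered}
Let $\Delta$ act without inversions on a connected graph. Suppose the stabilizer of each vertex and each edge $\sigma$ has a central element $z_\sigma$ with $\chi(z_\sigma)=1$. Then $\Delta$ is locally fibered.
\end{lemma}

\begin{proof}
Choose the $z_\sigma$ equivariantly. Fix a vertex $v$ and put $z\defeq z_v$. It suffices to put $z$ and any finite $X\subseteq\Delta^0$ in a fibered subgroup. Take a finite connected subgraph containing $v$ and $Xv$. Let $M$ be generated by $X$ and the elements $z_uz_e^{-1}=z_e^{-1}z_u$, for $e$ an edge of the subgraph and $u$ an endpoint of $e$. Then $z_u\in Mz\cap zM$ for every vertex $u$ of the subgraph.

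Since $z_u$ commutes with $z_uz_e^{-1}$, conjugation by $z^{\pm1}$ takes this generator into $M$. For $g\in X$ we have $gzg^{-1}=z_{gv}\in Mz\cap zM$, so $z^{\pm1}gz^{\mp1}\in M$ too. Thus $z$ normalizes $M$, and $\langle M,z\rangle$ is fibered.
\end{proof}

In the next lemma the edge homomorphisms need not be injective. The fundamental group is that of the corresponding graph of spaces.

\begin{lemma}\label{lem:graph}
Let $\Delta$ be the fundamental group of a connected graph of groups with good vertex groups and locally fibered edge groups. Then $\Delta$ is good.
\end{lemma}

\begin{proof}
A fibered group is a quotient of a finitely presented fibered group, namely one of the form $\langle a_1,\dots,a_k,t\mid t^{\pm1}a_it^{\mp1}=w_i^\pm(a_1,\dots,a_k)\rangle$. A map from a finitely presented group to $\Delta$ involves only finitely many generators and relations of $\Delta$. It therefore factors through the fundamental group $\Delta_1$ of a finite graph of groups that maps to the given one, with finitely presented vertex groups and fibered edge groups.

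Passing to the infinite cyclic cover of the graph of spaces, we see that $\Delta_1^0$ is the fundamental group of the same finite graph, with each group replaced by the kernel of $\chi$. The edge groups are now finitely generated, and the vertex groups map compactly to $\I$. Write $\I$ as the colimit of a sequence of finitely presented groups $N_r$. For large $r$, the maps on the vertex groups and the images of the stable letters lift to $N_r$. The finitely many edge relations hold after increasing $r$. So $\Delta_1^0\to\I$ is compact.
\end{proof}

\subsection{Filtering by weight}

Let $\B\defeq\B(S_3,x)$, with height function $W$, and put $\B_w\defeq\B^{W\le w}$.

An element of $\Gamma$ that preserves a cell of $\B$ fixes each of its curves. Indeed, the classes of these curves are orthogonal to $x$, so $\Gamma$ fixes them. In genus three, at most two of the curves have a given class $[d]$. Swapping two such oriented curves would swap two complementary summands of $[d]^\perp/\langle[d]\rangle$, which a power of $t_x$ cannot do. It follows that twists about the curves of a cell commute with its stabilizer in $\Gamma$.

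\begin{lemma}\label{lem:level}
Level cells of $\B$ have dimension at most $1$. Each level cell $\sigma$ of weight at least $2$ is of one of the following kinds.
\begin{enumerate}
\item[(a)] A vertex with three curves, whose descending link is $\LL_3$.
\item[(b)] A vertex with two curves $c,d$, whose descending link is $\A$.
\item[(c)] An edge whose descending link is connected.
\item[(d)] An edge with curves $c,d,d'$, one of whose pieces is a sphere bounded by $d$, $d'$ and both sides of $c$. Its descending link is non-empty.
\end{enumerate}
In cases (b) and (d), every other cell with top face $\sigma$ has a curve of class $[c]+[d]$.
\end{lemma}

\begin{proof}
Adding $\partial R$ changes $W$ by the number of outputs of $R$ minus the number of inputs. So each piece of a level cell has equally many of both, and hence has even Euler characteristic. These Euler characteristics are negative and sum to $-4$, so there are at most two pieces.

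Divide a piece along $n\ge1$ new curves, so that the lower piece gets $i$ of the old inputs and $o$ of the old outputs. This direction descends exactly when $i-o>n$. A vertex with three curves has a planar piece, so $n=1$ and $(i,o)$ is $(2,0)$, $(3,0)$ or $(3,1)$. These are the in-arcs, middle curves and out-arcs. In a piece with two inputs, the descending directions are the single curves separating the inputs from the outputs. In a piece with one input there are none. In all cases the class of the new curve is a non-empty sum of classes of old curves. So every disjoint family of such curves gives a reduced multicurve, and spans a simplex of the descending link. This proves (a) and (b).

Each piece of a level edge is a four-holed sphere or a two-holed torus. Two tori occur only in weight $1$. With two spheres, the descending link is a join of two non-empty sets, which is case (c). One piece of each kind is case (d).
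\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transv}]
By Lemmas~\ref{lem:torus}, \ref{lem:sphere} and~\ref{lem:level}, each inclusion $\B_{w-1}\to\B_w$ with $w\ge2$ is bijective on $\pi_0$ and surjective on $\pi_1$. Since $\B$ is contractible, all the $\B_w$ are connected, and $\Gamma$ is the colimit of the groups $\Gamma(\B_w)$. We show by induction on $w$ that these are good.

The complex $\B_1$ is a graph whose vertices are the curves $c$ of class $x$. So $\Gamma(\B_1)$ is the fundamental group of a graph of groups with vertex groups $\I_c\times\langle T_c\rangle$. These are good: for a finitely presented $\Delta_1$ mapping to such a product, the map $\Delta_1^0\to\I_c$ extends to $\Delta_1$ by projecting to the first factor. Each edge group has a central twist with $\chi=1$, so it is locally fibered. By Lemma~\ref{lem:graph}, $\Gamma(\B_1)$ is good.

Now let $w\ge2$. For an oriented curve $c$, consider the graph formed by the cells of weight $w$ of kinds (b) and (d) in which this curve plays the role of $c$. Let $\Lambda$ be a component of that graph, and $H$ the stabilizer of $(c,\Lambda)$ in $\Gamma$. Let $D$ be the set of points with $W=w-\frac12$ in cells whose top face lies in $\Lambda$. It is a connected complex on which $H$ acts. It lies in the part of $\B_w$ where $W\le w-\frac12$, which deformation retracts to $\B_{w-1}$. So we have maps
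\[
\Gamma(\B_{w-1})\longleftarrow H(D)\longrightarrow H\text{.}
\]

We claim that $H(D)$ is locally fibered. Each cell meeting $D$ in its interior has curves $c,d,e$ with $x=k[c]+l[d]$ and $[e]=[c]+[d]$. The multitwist
\[
T_c^{\,k^2-kl}\;T_d^{\,l^2-kl}\;T_e^{\,kl}
\]
acts on homology as $t_x$. It lies in $H$ and is central in the stabilizer of the cell. So Lemma~\ref{lem:fibered} applies to the $1$-skeleton of the universal cover of $D$.

Next we claim that $H$ is good. In case (d), the curves $d$ and $d'$ become isotopic after cutting along $c$ and capping. So $\Lambda$ determines a single curve $\bar d$ in $S_2$, and $\kappa(H)$ commutes with $T_{\bar d}$. Therefore
\[
\kappa_0(g)\defeq\kappa(g)\,T_{\bar d}^{-l^2\chi(g)}
\]
defines a homomorphism $H\to\I_2$ that agrees with $\kappa$ on $H\cap\I$. If a finitely presented $\Delta_1$ maps to $H$, then $\Delta_1^0$ maps into $\I_c\cap\kappa^{-1}(F')$, where $F'$ is the image of $\Delta_1$ under $\kappa_0$. This group $F'$ is finitely generated, so $\Delta_1^0\to\I$ is compact by Proposition~\ref{prop:stab}.

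Finally, consider the kernel of $\pi_1(\B_{w-1})\to\pi_1(\B_w)$. Cells of kinds (a) and (c) contribute nothing to it. A vertex of kind (b) kills the loops in its descending link, which lies in some $D$. An edge $\sigma$ of kind (d) kills the loops in the join of $\partial\sigma$ with its descending link. This join consists of arcs in some $D$, together with cones at the two endpoints of $\sigma$. The descending links of the endpoints are connected, so these loops can be pushed into $D$. Thus the kernel is normally generated by loops lying in the various $D$.

It follows that $\Gamma(\B_w)\to\Gamma$ factors through the quotient of $\Gamma(\B_{w-1})$ by the images of all the groups $\pi_1(D)$. This quotient is the fundamental group of a star of groups. Its center is $\Gamma(\B_{w-1})$, and it has one edge $H(D)$ leading to a leaf $H$ for each orbit of pairs $(c,\Lambda)$. It is good by Lemma~\ref{lem:graph}, and hence so is $\Gamma(\B_w)$.
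\end{proof}

\section{The proof}\label{sec:proof}

Put $Q\defeq\Sp_6(\Z)$, and write $\I=\FF/K$ with $\FF$ free of finite rank. A \emph{lift} of $q\in Q$ is an endomorphism of $\FF$ that induces on $\I$ the conjugation by some preimage of $q$ in $\Mod_3$. Let $\mathcal{X}$ be the finite generating set of $Q$ consisting of the $x_\alpha(\pm1)$. Fix a lift $\hat q$ of each $q\in Q$, such that for $s\in\mathcal{X}$ the lifts of $s$ and $s^{-1}$ induce inverse automorphisms of $\I$. For a word $u=s_1\cdots s_r$ in $\mathcal{X}$, put $\lambda_u\defeq\hat s_1\circ\cdots\circ\hat s_r$.

\begin{lemma}\label{lem:generation}
There is a finite set $J\subseteq K$ such that the sets $\lambda_u(J)$ normally generate $K$.
\end{lemma}

\begin{proof}
Let $\Phi$ be free on the $x_\alpha(1)$. By Citations~\ref{cit:sp}(1) and~\ref{cit:123}, the group $\Mod_3\times_Q\Phi\cong\I\rtimes\Phi$ is finitely presented. So it is defined by a finite set $J\subseteq K$ together with the relations $sas^{-1}=\hat s(a)$, for $s\in\mathcal{X}$ and $a$ in a basis of $\FF$. Enlarge $J$ to contain the elements $\lambda_{ss^{-1}}(a)a^{-1}$.

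Let $N$ be the quotient of $\FF$ by all the $\lambda_u(J)$. The $\hat s$ induce an action of $\Phi$ on $N$, and the defining relations of $\I\rtimes\Phi$ hold in $N\rtimes\Phi$. Hence $N\to\I$ is an isomorphism.
\end{proof}

Let $K_r$ be the normal closure of the $\lambda_u(J)$ with $|u|\le r$, and put $N_r\defeq\FF/K_r$. Then $N_r$ is finitely presented, $K=\bigcup K_r$, and $\hat s(K_r)\subseteq K_{r+1}$ for $s\in\mathcal{X}$. We must show that the $K_r$ stabilize.

\begin{definition}[Bounded, equivalent]
A family of lifts $(\phi_i)_{i\in I}$ is \emph{bounded} if for every $r$ there is an $r'$ with $\phi_i(K_r)\subseteq K_{r'}$ for all $i$. Two families are \emph{equivalent}, written $\phi_i\sim\phi'_i$, if there is a single $r$ such that, for all $i$, the maps $\FF\to N_r$ induced by $\phi_i$ and $\phi'_i$ are conjugate.
\end{definition}

Termwise composition makes the equivalence classes of bounded families into a monoid $\mathcal{M}(I)$. Constant families are bounded, and two lifts of the same element give equivalent constant families.

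\begin{definition}[Tame]
A finitely generated subgroup $U\le Q$ is \emph{tame} if there is a bounded family $(\phi_g)_{g\in U}$, with $\phi_g$ a lift of $g$, such that $\phi_{gs}\sim\phi_g\hat s$ for each fixed $s\in U$. We call such a family a \emph{section} of $U$.
\end{definition}

It is enough to check this condition for $s$ in a symmetric generating set.

\begin{lemma}\label{lem:tame}
Sections are unique up to equivalence, and satisfy $\phi_{gg'}\sim\phi_g\phi_{g'}$ as families indexed by $U\times U$. Conjugates and finitely generated subgroups of tame subgroups are tame. An internal semidirect product of two tame subgroups is tame.
\end{lemma}

\begin{proof}
Let $\psi$ and $\psi'$ be families indexed by $I\times U$, with $\psi_{i,1}\sim\psi'_{i,1}$. Suppose both satisfy the recursion $\psi_{i,gs}\sim\psi_{i,g}\hat s$ for $s$ in a finite symmetric generating set. Choose one $r$ that witnesses these finitely many equivalences. Precomposition with $\hat s$ preserves conjugacy of maps to $N_r$. So by induction on the length of $g$, the same $r$ witnesses $\psi_{i,g}\sim\psi'_{i,g}$. The first sentence of the lemma follows.

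A section restricts to any subgroup. If $\phi$ is a section of $U$, then $g\mapsto\hat q\,\phi_{q^{-1}gq}\,\widehat{q^{-1}}$ is a section of $qUq^{-1}$. When $q$ normalizes $U$, uniqueness therefore gives $\phi_g\hat q\sim\hat q\,\phi_{q^{-1}gq}$. Now let $U'$ be a subgroup with section $\phi'$ that normalizes $U$ and meets it trivially. The last formula shows that $g'g\mapsto\phi'_{g'}\phi_g$ is a section of $U'U$.
\end{proof}

\begin{lemma}\label{lem:unipotent}
For every system of positive roots, the subgroup of $Q$ generated by the corresponding $x_\alpha(1)$ is tame.
\end{lemma}

\begin{proof}
We begin with $\langle t_x\rangle$. Let $\phi_+$ and $\phi_-$ be lifts inducing conjugation by $T_c$ and $T_c^{-1}$, where $[c]=x$. Given $r$, let
\[
\Delta\defeq\langle N_r,t\mid t^{\pm1}at^{\mp1}=\phi_\pm(a)\text{ for $a$ in a basis of }\FF\rangle\text{.}
\]
This finitely presented group maps to $\Gamma$, and $\Delta^0$ is the image of $\FF$. By Proposition~\ref{prop:transv}, the map $\Delta^0\to\I$ lifts to some $N_{r'}$. After increasing $r'$, this lift is the identity on generators. The sets $\phi_\pm^n(K_r)$ are trivial in $\Delta^0$, so they lie in $K_{r'}$ for all $n\ge0$. Thus the powers of $\phi_+$ and $\phi_-$ form a bounded family. It is a section of $\langle t_x\rangle$, since $\phi_\pm\phi_\mp$ is a lift of $1$.

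The class $x$ was an arbitrary primitive class, so long root subgroups are tame. A short root subgroup lies in $\langle t_y\rangle\times\langle t_z\rangle\times\langle t_{y+z}\rangle$ for two orthogonal members $y,z$ of a symplectic basis, so it is tame as well. The group in the statement is an iterated semidirect product of root subgroups, and Lemma~\ref{lem:tame} applies.
\end{proof}

The next step encodes bounded generation in a single element over a large ring, in the spirit of Carter, Keller and Paige (see \cite{morris07}).

\begin{lemma}\label{lem:conjugates}
There is a bounded family $(\psi_{q,q'})_{q,q'\in Q}$, with $\psi_{q,q'}$ a lift of $q^{-1}q'q$, such that $\psi_{q,q'}\,\hat s\sim\hat s\,\psi_{qs,q'}$ for each $s\in\mathcal{X}$.
\end{lemma}

\begin{proof}
Let $I$ be a set. For $a\in\Z^I$, send $x_\alpha(a)$ to the family $(\phi_{x_\alpha(a_i)})_{i\in I}$, where $\phi$ is a section of the root subgroup. Each Steinberg relation involves only roots from one positive system. So by Lemmas~\ref{lem:tame} and~\ref{lem:unipotent} this defines a homomorphism $\St(\Z^I)\to\mathcal{M}(I)$. It is natural in $I$, and it takes the constant element $s\in\mathcal{X}$ to the constant family $\hat s$.

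Now let $I=Q\times Q$. By Citation~\ref{cit:sp}(2), there are $\sigma,\sigma'\in\St(\Z^I)$ whose images in $\Sp_6(\Z^I)=Q^I$ are the two projections $I\to Q$. We can take $\sigma'$ to depend only on the second coordinate. Let $\psi$ be the family obtained by composing the lifts of the letters of $\sigma^{-1}\sigma'\sigma$.

Reindexing by $(q,q')\mapsto(qs,q')$ fixes $\sigma'$. It takes $\sigma$ to an element with the same image in $Q^I$ as $\sigma s$, and by Citation~\ref{cit:sp}(3) the two differ by a central element. So it takes $\sigma^{-1}\sigma'\sigma$ to $s^{-1}(\sigma^{-1}\sigma'\sigma)s$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Choose $k$ so that $\psi_{q,q'}(K_0)\subseteq K_k$ for all $q,q'$, and so that $N_k$ witnesses the finitely many equivalences in Lemma~\ref{lem:conjugates}. We claim that
\begin{equation}\label{eq:cost}
\psi_{q,q'}(K_r)\subseteq K_{r+k}\qquad\text{for all }q,q'\in Q\text{ and }r\ge0\text{.}
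\end{equation}
This holds for $r=0$. The group $K_{r+1}$ is normally generated by $K_r$ and the $\hat s(K_r)$ with $s\in\mathcal{X}$. If \eqref{eq:cost} holds for $r$, then
\[
\hat s\,\psi_{qs,q'}(K_r)\subseteq\hat s(K_{r+k})\subseteq K_{r+k+1}\text{.}
\]
The maps $\psi_{q,q'}\,\hat s$ and $\hat s\,\psi_{qs,q'}$ are conjugate modulo $K_k$, so $\psi_{q,q'}\,\hat s(K_r)\subseteq K_{r+k+1}$ too. This proves the claim.

Let $u$ be a word of length $k+1$ in $\mathcal{X}$, representing $\bar u\in Q$. Both $\lambda_u$ and $\psi_{1,\bar u}$ are lifts of $\bar u$, so they are conjugate modulo some $K_n$. There are finitely many such words, so one $n$ works for all of them. For $r\ge n$, it follows from \eqref{eq:cost} that $\lambda_u(K_r)\subseteq K_{r+k}$. But $K_{r+k+1}$ is normally generated by $K_{r+k}$ and these sets $\lambda_u(K_r)$. Hence $K_{r+k+1}=K_{r+k}$ for all $r\ge n$. We conclude that $\I_3=N_{n+k}$ is finitely presented.
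\end{proof}

\end{document}
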